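\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\VV{{\mathbb V}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Bcal{{\mathcal B}}
\def\Lcal{{\mathcal L}}
\def\Ncal{{\mathcal N}}
\def\Xcal{{\mathcal X}}
\def\hh{{\mathfrak h}}
\def\nn{{\mathfrak n}}
\def\qq{{\mathfrak q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Calabi--Yau Manifolds Fibred in Simple Abelian Varieties]
{Calabi--Yau Manifolds\\ Fibred in Simple Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

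\begin{abstract}
We prove that a Calabi--Yau manifold fibred in simple abelian varieties over a
base of dimension $m$ has dimension at most $2m+1$. The bound is attained. The
base may be singular, and no condition is imposed on the degenerate fibres.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Matsushita \cite{Ma}, a non-trivial fibration on a projective
hyperk\"ahler manifold has abelian varieties as its general fibres, and their
dimension equals that of the base. On a Calabi--Yau manifold an abelian fibre
can be larger than the base, as is shown by the threefolds fibred in abelian
surfaces over a line. The problem is to decide how much larger it can be. We
solve this problem for simple abelian varieties: the analogue of Matsushita's
equality is the inequality
$$
\dim X\le 2\dim B+1 .
$$

We work over $\CC$. A \emph{Calabi--Yau manifold} is a simply connected smooth
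projective variety $X$ with trivial canonical bundle such that
$H^0(X,\Omega^i_X)=0$ for $0<i<\dim X$. An \emph{abelian fibration} is a
surjective morphism $f\colon X\to B$ with connected fibres onto a normal
projective variety of dimension $m\ge1$, whose general fibre is an abelian
variety of dimension $g\ge1$. We do not assume that $f$ is equidimensional or
that it has a rational section, and multiple fibres are allowed in every
codimension.

\begin{theorem}\label{main}
Let $f\colon X\to B$ be an abelian fibration on a Calabi--Yau manifold. Then
the general fibre contains an abelian subvariety of dimension $v$ with
$1\le v\le \dim B+1$. In particular, if the very general fibre is simple, then
$$
\dim X\le 2\dim B+1 .
$$
\end{theorem}

\begin{example}
Let $d\ge4$ and $g=(d-1)(d-2)/2$. The moduli space of stable sheaves on $\PP^2$
with Hilbert polynomial $dt+1$ is smooth, irreducible and projective. It is
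fibred in Jacobians over the space $\PP^{g-1+3d}$ of curves of degree $d$, and
its canonical bundle is the pull back of $O(-3d)$, see \cite{LP}, \cite{W}. So
the inverse image $X$ of a very general linear subspace $\PP^{g-1}$ is smooth
with trivial canonical bundle, and its very general fibre is simple.

The part of $X$ over a general line has a section, and the vanishing cycles
generate the first homology of its fibre. This part is therefore simply
connected, and by Zariski's theorem on hyperplane sections so is $X$. A
decomposition of $X$ as a product would decompose the fibration. This is
impossible, since $\PP^{g-1}$ is not a product and an abelian variety has no
simply connected factor. As $\dim X=2g-1$ is odd, $X$ is a Calabi--Yau manifold
by \cite{Be}, and it attains the bound. Other examples with $g=m+1$ come from
linear systems on Enriques surfaces, see Sacc\`a \cite{S}.
\end{example}

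The problem of bounding $g$ was studied by Zhang and Zuo \cite{Z-Z} for
semi-stable fibrations over a smooth base. They proved that $\dim X\le3$ if
$B=\PP^1$. For bases of higher dimension they assumed maximal variation and
obtained a bound by a constant depending on $B$. Theorem \ref{main} needs none
of these hypotheses and its bound depends only on $\dim B$. We do not prove the
inequality for all abelian fibrations: for non-simple fibres we get only the
first assertion of the theorem and Remark \ref{variation}.

The proof compares two counts of parameters. Rational curves on $X$ move in
families of dimension at least $\dim X-3$, while a family of rational curves on
$B$ of dimension more than $2m-2$ must break. Such a comparison was used by
Cho, Miyaoka and Shepherd-Barron \cite{CMSB} for Lagrangian fibrations with a
section. Our difficulty is that rational curves on $B$ need not lift to $X$,
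even locally. (Multiple fibres do occur on Calabi--Yau manifolds, cf.\
\cite{KOS}.) We therefore work with curves that lift in a topological sense.
We show that such curves exist, that they have enough deformations, and that
they can be made to break into curves of the same kind.

\section{The Proof of Theorem (1.1).}

Put $n=m+g$ and fix a projective embedding of $B$. Choose a smooth affine dense
open subset $B^\circ\subset B$ such that $X^\circ=f^{-1}(B^\circ)$ is a torsor
under an abelian scheme $A\to B^\circ$ and has a finite \'etale multisection,
say of degree $N$. Summing the differences with the points of the multisection
gives a morphism
$$
\nu\colon X^\circ\to A,\qquad \nu(x+a)=\nu(x)+Na .
$$
Let $\Lambda$ be the kernel of $\exp\colon\Lie A\to A$. It is a variation of
Hodge structure of weight $-1$, and the torsion of $A$ is
$\Lambda_\QQ/\Lambda$. The finite \'etale cover $Z=\nu^{-1}(0)$ is a torsor
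under $A[N]$. The differences $z_i-z_j$ of its local sections define a class
$$
\alpha\in H^1(B^\circ,\Lambda_\QQ/\Lambda),
$$
which is the class of the torsor $\nu^{-1}(A_{\rm tors})$. We use the same
letters for pull backs of these objects.

By a \emph{curve} we shall mean, unless stated otherwise, a non-constant
morphism $c\colon\PP^1\to B$ whose image meets $B^\circ$. It need not be
birational onto its image. We write $C^\circ=c^{-1}(B^\circ)$, with inclusion
$j\colon C^\circ\to\PP^1$ and complement $\Sigma$. Let $\Lcal$ be the Lie
algebra of the N\'eron model of $c^*A$ over $\PP^1$. This vector bundle is
${\rm Gr}_F^{-1}$ of Deligne's canonical extension, and the inclusion of
$\Lambda$ in $\Lie A$ extends to a map $j_*\Lambda\to\Lcal$. A meromorphic
section $s$ of $c^*A$ near a point of $\Sigma$ extends to the N\'eron model,
and a multiple of it lies in the identity component. Hence near that point
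\begin{equation}\label{neron}
ks=\exp\ell\qquad\text{for some $k\ge1$ and some section $\ell$ of $\Lcal$.}
\end{equation}

By Zucker \cite{Z} the group $H^i(\PP^1,j_*\Lambda_\QQ)$ carries a pure Hodge
structure of weight $i-1$, and the natural map gives an isomorphism
\begin{equation}\label{zucker}
H^i(\PP^1,j_*\Lambda_\CC)/F^0\;\cong\;H^i(\PP^1,\Lcal).
\end{equation}
We put
$$
V(c)=H^1(\PP^1,j_*\Lambda_\QQ),\quad p(c)=h^1(\Lcal),\quad q(c)=h^0(\Lcal),
\quad v(c)=g-q(c).
$$
Then $q(c)$ is the dimension of the largest constant abelian subscheme of
$c^*A$. The Hodge structure $V(c)$ has types $(1,-1)$, $(0,0)$, $(-1,1)$, with
$h^{-1,1}=p(c)$. As a subspace of $H^1(C^\circ,\Lambda_\QQ)$ it consists of the
classes that vanish on small punctured discs around the points of $\Sigma$. It
is also the image of $H^1_c(C^\circ,\Lambda_\QQ)$, and it is the part $W_0$ of
lowest weight.

We call $c$ \emph{admissible} if $c^*\alpha$ is the image of a class
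$\lambda\in V(c)$. The possible $\lambda$ then form a coset of a lattice of
full rank in $V(c)$.

\begin{lemma}\label{lifts}
i) If $c$ has a holomorphic lift to $X$ near a point of $\Sigma$, then $\alpha$
vanishes on a small punctured disc around that point.

ii) If $c$ has a $C^\infty$ lift $\PP^1\to X$ which is holomorphic near
$\Sigma$, then $c$ is admissible.
\end{lemma}

\begin{proof}
Let $y$ be a $C^\infty$ lift over an open subset of $C^\circ$. Locally we write
$y=z_i+\exp\eta_i$, with $z_i$ a section of $Z$ and $\eta_i$ a $C^\infty$
section of $\Lie A$. Then $\eta_j-\eta_i$ is a cocycle with values in
$\frac1N\Lambda$, and its class $[y]$ in $H^1$ with coefficients in
$\Lambda_\QQ$ maps to $\alpha$. Suppose that $y$ extends holomorphically over a
point of $\Sigma$. We apply \eqref{neron} to $s=\nu(y)=\exp(N\eta_i)$ and find
that $kN\eta_i-\ell$ takes values in $\Lambda$. Hence $[y]=0$ on the punctured
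disc. Both assertions follow.
\end{proof}

The curves of a given degree form a scheme of finite type. We divide it into
finitely many smooth irreducible strata, over each of which the sets $\Sigma$
form a finite \'etale cover. Over a stratum the family of pairs
$(\PP^1,\Sigma)$ is topologically locally trivial. So admissibility is constant
along it and $c\mapsto c^*\alpha$ is a flat section. After refining the strata,
the $V(c)$ form a polarizable variation of Hodge structure with an integral
lattice, and $p$, $q$ and $v$ are constant. We call a stratum \emph{dominating}
if its curves sweep out a dense subset of $B$. The following will be proved in
Section 3.

\begin{proposition}\label{existence}
There is a dominating stratum of admissible curves.
\end{proposition}

We count the deformations of an admissible curve by regluing $X$ along
translations, so that the curve lifts. Such Tate--Shafarevich twists go back to
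Kodaira; see \cite{B-Ts} for their use in the study of rational curves on K3
surfaces.

\begin{proposition}\label{deform}
At an admissible curve $c$, the locus of admissible curves in $\Hom(\PP^1,B)$
has dimension at least $m+v(c)+p(c)$.
\end{proposition}

\begin{proof}
Cover $\PP^1$ by finitely many discs $U_i$, each containing at most one point
of $\Sigma$, so that the closures of the overlaps $U_{ij}$, $i\ne j$, lie in
$C^\circ$. We take all data below to be defined on slightly larger discs. A
class in $V(c)_\CC$ vanishes on each $U_i\setminus\Sigma$, so it is represented
by a cocycle of flat sections on the $U_{ij}$. Let $(\lambda_{ij})$ be a
rational cocycle representing a lift of $\alpha$. By \eqref{zucker} we can also
choose a vector space $P$ of complex cocycles $\xi=(\xi_{ij})$ which maps
isomorphically onto $H^1(\Lcal)$.

The torsor $\nu^{-1}(A_{\rm tors})$ has sections $x_i$ over
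$U_i\setminus\Sigma$ with $x_i-x_j=\exp\lambda_{ij}$. Each $x_i$ is a single
valued branch of an algebraic multisection. As $X$ is proper, it extends to a
holomorphic map $U_i\to X$.

Let $W$ be a small neighbourhood of the graph of $c$ in $\PP^1\times B$. The
part of $W$ over $U_{ij}$ lies in $\PP^1\times B^\circ$, and $\lambda_{ij}$ and
$\xi_{ij}$ extend to it as flat sections that still satisfy the cocycle
relation. They map to holomorphic sections of $\Lie A$. We glue the manifolds
$$
\Xcal_i=\{(t,x,\xi)\in U_i\times X\times P : (t,f(x))\in W\}
$$
over $U_{ij}$ by the translations $x\mapsto x+\exp(\lambda_{ij}+\xi_{ij})$ from
$\Xcal_j$ to $\Xcal_i$. The result is a complex manifold $\Xcal$ with a
submersion to $\PP^1\times P$ and a map to $B$.

Translation by a local holomorphic section of $A$ preserves the holomorphic
volume form of $X$. Indeed, that form is locally a form from the base times a
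translation invariant relative form. So the relative canonical bundle of
$\Xcal$ over $\PP^1\times P$ is trivial. The $x_i$ glue to a section over
$\PP^1\times\{0\}$, whose normal bundle has rank $n+p$ and degree $0$. The germ
$\mathcal D$ of its deformations therefore has dimension at least
$h^0-h^1=n+p$.

A point of $\mathcal D$ consists of a curve $c'$ near $c$, a small $\xi\in P$,
and holomorphic lifts $y_i\colon U_i\to X$ of $c'$ with
$y_i-y_j=\exp(\lambda_{ij}+\xi_{ij})$. Take a partition of unity $(\chi_k)$ and
put $\eta_i=\sum_{k\neq i}\chi_k(\lambda_{ik}+\xi_{ik})$. The maps
$y_i-\exp\eta_i$ glue to a $C^\infty$ lift of $c'$ which is holomorphic away
from the closures of the overlaps. So $c'$ is admissible by Lemma \ref{lifts}.

It remains to show that the fibre of $\mathcal D\to\Hom(\PP^1,B)$ over $c$ has
dimension at most $q$, for $n+p-q=m+v+p$. Suppose that $c'=c$. Outside a fixed
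small neighbourhood of $\Sigma$ we have $y_i-x_i=\exp\ell_i$ with $\ell_i$
small. This logarithm continues to a single valued section of $\Lie A$ on
$U_i\setminus\Sigma$. By \eqref{neron} a multiple of $\ell_i$ differs from a
section of $\Lcal$ by a section of $j_*\Lambda$. Hence $\ell_i$ is a section of
$\Lcal$ on all of $U_i$. On the overlaps $\ell_i-\ell_j$ and $\xi_{ij}$ are
small and have the same exponential, so they agree in $\Lcal$. Thus $\xi$ maps
to zero in $H^1(\Lcal)$, which means that $\xi=0$. The $\ell_i$ then form a
global section, and the fibre injects into $H^0(\Lcal)$.
\end{proof}

Components of a limit of admissible curves need not be admissible. The next
proposition lets us spend the $p$ additional parameters on preventing this. It
will be proved in Section 4.

\begin{proposition}\label{hodge}
Let $\VV$ be a polarizable integral variation of Hodge structure of types
$(1,-1)$, $(0,0)$, $(-1,1)$, with $h^{-1,1}=p$, on a smooth irreducible variety
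$S$. Let $\Gamma$ be a coset of a lattice of full rank in a fibre of $\VV_\QQ$.
Then there exist a smooth irreducible variety $T$, quasi-finite over $S$, with
$\dim T\ge\dim S-p$, and a global flat section of $\VV_\QQ$ over $T$ whose
values are parallel transports of an element of $\Gamma$.
\end{proposition}

\begin{lemma}\label{limit}
Let $Y\to R$ be a morphism from a smooth projective surface to a smooth
projective curve, whose fibres are reduced nodal curves of genus $0$. Let
$e\colon Y\to B$ be a morphism. Suppose that over a dense open subset of $R$
the fibres give curves $c_r$, and that $c_r^*\alpha$ lifts to a global flat
section $\lambda_r\in V(c_r)$. Then $e$ is admissible on every component $C_1$
of a fibre which is not contracted and whose image meets $B^\circ$.
\end{lemma}

\begin{proof}
Put $Y^\circ=e^{-1}(B^\circ)$. Let $\Acal\to Y^\circ$ be the pull back of the
dual of $A$, and let $\bar\Acal\to Y$ be a smooth projective compactification.
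Multiplication by integers splits the Leray spectral sequence of an abelian
scheme. So $H^1(Y^\circ,\Lambda_\QQ)$ is a direct summand of the mixed Hodge
structure $H^2(\Acal,\QQ(1))$, compatibly with restriction to subvarieties of
$Y^\circ$. For general $r$ the image of $H^2(\bar\Acal_r,\QQ(1))$ in
$H^1(C_r^\circ,\Lambda_\QQ)$ is $W_0=V(c_r)$.

By semi-simplicity of the monodromy, $\lambda_r$ lifts to an invariant class on
$\bar\Acal_r$. By the global invariant cycle theorem this class extends to
$\bar\Acal$, see \cite[4.1.1, 4.2.6]{D}. We obtain a class
$\tilde\lambda\in W_0H^1(Y^\circ,\Lambda_\QQ)$ which restricts to $\lambda_r$.
Its restriction to $C_1^\circ=C_1\cap Y^\circ$ again lies in $W_0$, that is, in
$V(e|_{C_1})$.

The class $\alpha-\tilde\lambda\in H^1(Y^\circ,\Lambda_\QQ/\Lambda)$ vanishes
on $C_r^\circ$ for general $r$. Let $C_1'$ be the complement in $C_1^\circ$ of
the nodes of the fibre. The map $Y\to R$ is a submersion along $C_1'$, so a
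compact deformation retract of $C_1'$ can be pushed within $Y^\circ$ into a
nearby fibre. Hence $\alpha-\tilde\lambda$ vanishes on $C_1'$. It then vanishes
on $C_1^\circ$, because $\pi_1(C_1')\to\pi_1(C_1^\circ)$ is surjective.
\end{proof}

We can now prove the theorem. By Proposition \ref{existence} there is a least
degree $\delta$ of a dominating stratum of admissible curves. Remove from
$B^\circ$ the closures of the sets swept out by the non-dominating admissible
strata of degree $\le\delta$, and call the resulting dense open set $B'$. An
admissible curve that meets $B'$ has degree at least $\delta$, and if its
degree is $\delta$ it lies in a dominating stratum.

Take a dominating admissible stratum of degree $\delta$ of the largest
dimension, and let $S$ be its open subset of curves that meet $B'$. Proposition
\ref{deform} gives
$$
\dim S\ge m+v+p .
$$
For $c\in S$ a complement to the constant part of $c^*A$ has dimension $v$. So
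the general fibre of $f$ contains an abelian subvariety of dimension $v$, and
we have to show that $1\le v\le m+1$.

Suppose that $v=0$. Then $c^*A$ is constant, so $V(c)=0$ and $c^*\alpha=0$. As
$\Lambda$ is constant, this says that $Z$ has trivial monodromy over $C^\circ$.
The pull back of $X$ to $C^\circ$ is then a product. Since $S$ is dominating,
$X$ would be uniruled, which it is not.

Suppose that $v\ge m+2$. We apply Proposition \ref{hodge} to the coset of lifts
of $\alpha$. It gives a variety $T$, quasi-finite over $S$, with
$$
\dim T\ge m+v\ge 2m+2,
$$
over which $\alpha$ has a global flat lift. Choose a curve $c$ in this family
and $t_0,t_1,t_2\in\PP^1$ with distinct images $b_0,b_1,b_2\in B'$. Choose a
hyperplane $H$ which contains $b_2$ but neither $b_0$ nor $b_1$. The conditions
$$
c'(t_0)=b_0,\qquad c'(t_1)=b_1,\qquad c'(t_2)\in H
$$
are locally given by $2m+1$ equations on $T$. So they hold on a non-constant
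family over a smooth algebraic curve $R^\circ\to T$, with completion $R$. After
a finite base change, semi-stable reduction extends $\PP^1\times R^\circ\to B$
to a map $e\colon Y\to B$ as in Lemma \ref{limit}.

Assume that in each fibre of $Y\to R$ only one component is not contracted by
$e$. This component has multiplicity one, so we can blow down all the others,
and $e$ descends to a $\PP^1$-bundle over $R$. The sections given by
$t_0,t_1,t_2$ are disjoint, because their images in $B$ are. So the
trivialization over $R^\circ$ extends to $R$. Now $e$ contracts
$\{t_0\}\times R$, hence every $\{t\}\times R$, and the family is constant. As
this is not so, some fibre has at least two components that are not contracted.

The image of that fibre is connected and contains $b_0$. Thus one of these
components passes through $b_0\in B'$. It has degree less than $\delta$, and it
is admissible by Lemma \ref{limit}. This contradicts the choice of $B'$ and
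proves the theorem.

\begin{remark}\label{variation}
Over a finite cover of $B^\circ$ the scheme $A$ is isogenous to a product of
abelian schemes whose very general fibres are simple. If each factor has a
generically finite moduli map, then none of them is constant along a curve
through a very general point. In that case $q=0$ on $S$, and the proof again
gives $\dim X\le 2\dim B+1$.
\end{remark}

\section{Rational curves on the orbifold base}

In this section we prove Proposition \ref{existence}. We first define an open
part of the orbifold base of $f$, in the spirit of Campana \cite{C}.

The valuation of a prime divisor $E\subset X\setminus X^\circ$ restricts to a
multiple of a divisorial valuation of $\CC(B)$. So there is a smooth projective
modification $B_1\to B$, an isomorphism over $B^\circ$, on which each such $E$
dominates a divisor $D$, with a ramification index $e_E$. For each divisor $D$
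arising in this way let $e_D$ be the greatest common divisor of the $e_E$ with
$E$ over $D$.

Let $B_2\subset B_1$ be an open set consisting of $B^\circ$ and a dense open
part of each such $D$. We take these parts smooth and disjoint, and so small
that the following holds. For every $b\in D\cap B_2$ and every $E$ over $D$
there is a point of $E$ over $b$ at which $X\dashrightarrow B_1$ is defined and
has, in local coordinates, the form
\begin{equation}\label{local}
(x_1,\ldots,x_n)\mapsto(x_1^{e_E},x_2,\ldots,x_m).
\end{equation}
Let $\Bcal\to B_2$ be the root stack of order $e_D$ along each $D$. It is a
smooth Deligne--Mumford stack containing $B^\circ$. The map $f$ lifts to a
morphism $X_2\to\Bcal$ on an open set $X_2\subset X$ whose complement has
codimension at least two.

The passage through positive characteristic in the next lemma is Mori's
\cite{Mo}. Lifting the Frobenius twist back to characteristic zero is the
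method by which Jovinelly, Lehmann and Riedl \cite{JLR} obtain free curves of
higher genus.

\begin{lemma}\label{free}
There exist a smooth projective curve $C$ of some genus, a point $x\in C$ with
a local coordinate $w$, and an algebraic family of morphisms
$h\colon C\to\Bcal$ with $h(x)\in B^\circ$, such that the map
$h\mapsto(h(x),\frac{dh}{dw}(x))$ to the tangent bundle of $B^\circ$ is
dominant.
\end{lemma}

\begin{proof}
The Ricci-flat metrics on $X$ have holonomy ${\rm SU}(n)$, cf.\ \cite{Be}, so
$T_X$ is stable. By \cite{M-R} it restricts to a stable bundle of degree $0$ on
a general complete intersection curve $C$ of suitably high degree. We may
assume that $C\subset X_2$, and we choose $x\in C\cap X^\circ$. Let
$h\colon C\to\Bcal$ be the induced map.

The map $T_X|_C\to h^*T_\Bcal$ is generically surjective, and $m<n$. Thus every
non-zero quotient bundle of $h^*T_\Bcal$ has a subsheaf of full rank which is a
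proper quotient of $T_X|_C$, and so it has positive degree. By \cite{H} the
bundle $h^*T_\Bcal$ is ample.

Spread these data out over a finitely generated subring of $\CC$ in which the
$e_D$ are invertible. At a general closed point the bundle is still ample.
There we compose $h$ with a power of the Frobenius endomorphism of $C$. By
ampleness the least slope of a quotient of the pull back tends to infinity with
that power. We therefore get a map $h'$ with $h'(x)\in B^\circ$ and
$$
H^1(C,h'^*T_\Bcal(-2x))=0 .
$$
These conditions define an open subset of the relative space of maps from $C$
to $\Bcal$. It is smooth over the base, since obstructions vanish, and it is
not empty. So it has a point over $\CC$. By the vanishing, evaluation of
$1$-jets at $x$ is submersive there.
\end{proof}

Bend-and-break now gives rational curves on $B$, but they need not lift to
$\Bcal$. We repair this by replacing most of such a curve by a disc from a
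nearby member of the family. The gluing is an elementary case of the gluing of
sprays in Oka theory, cf.\ \cite{F}.

\begin{lemma}\label{glue}
The curves $c\colon\PP^1\to B$ whose restriction to $\CC$ lifts to $\Bcal$
cover a non-empty Euclidean open subset of $B$.
\end{lemma}

\begin{proof}
We first work over an algebraic closure of $\CC(B)$ and let $y$ be the generic
point of $B$. By Lemma \ref{free} there is a one-dimensional family of maps $h$
with $h(x)=y$ along which $\frac{dh}{dw}(x)$ is not constant. This derivative
has a pole at some point of the completed parameter curve. Let $\epsilon$ be a
local parameter there. Then the rational map
$(w,\epsilon)\mapsto h_\epsilon(w)\in B$ is not defined at $(0,0)$.

On a resolution, the exceptional tree over this point has a connected image of
dimension one which contains $y$. So it has a component that is not contracted
and passes through $y$. After replacing $\epsilon$ by a root, the Puiseux
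expansion of this divisorial valuation gives a substitution
$$
w=w_0(\epsilon)+\epsilon^at,\qquad a\ge1,\quad w_0(0)=0,
$$
with $w_0$ a polynomial, such that the $t$-line at $\epsilon=0$ maps onto the
component. After translating $t$ we may assume that $y$ is the image of a point
$t_0\in\{0,\infty\}$.

All this is defined over a finite extension of $\CC(B)$. It therefore depends
holomorphically on $y$ in a small ball $U$ around a general point
$y_0\in B^\circ$. Put
$$
u_\epsilon(y,t)=h_{y,\epsilon}\big(w_0(y,\epsilon)+\epsilon^at\big).
$$
For bounded $t$ and small $\epsilon\ne0$ this is a holomorphic map to $\Bcal$.
Away from finitely many sections $t=t_j(y)$ it extends holomorphically to
$\epsilon=0$ as a map to $B$. The limit is a holomorphic map
$u_0\colon U\times\PP^1\to B$, non-constant in $t$, with $u_0(y,t_0)=y$. The
last property shows that $\partial u_0/\partial y$ is invertible at $(y_0,t)$
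for all but finitely many $t$.

Shrink $U$ and choose $\rho$ so large that $|t_j(y)|<\rho$, that
$u_0(y,t)\in B^\circ$ for $\rho\le|t|<\infty$, and that
$\partial u_0/\partial y$ is invertible for $\rho\le|t|\le2\rho$. On this
annulus we can write
$$
u_\epsilon(y,t)=u_0(\varphi_\epsilon(y,t),t),\qquad \varphi_0(y,t)=y,
$$
with $\varphi$ holomorphic for $(y,\epsilon)$ near $(y_0,0)$. We look for
bounded holomorphic maps $y_1$ on $|t|<2\rho$ and $y_2$ on
$\rho<|t|\le\infty$, with values near $y_0$, such that
$$
y_2(t)=\varphi_\epsilon(y_1(t),t)\quad\text{for }\rho<|t|<2\rho,
\qquad y_2(\infty)=y .
$$
At $\epsilon=0$ these equations are linear, and by the Laurent decomposition
the map $(y_1,y_2)\mapsto(y_2-y_1,y_2(\infty))$ is an isomorphism of Banach
spaces. The implicit function theorem gives solutions that depend
holomorphically on $(y,\epsilon)$ and are equal to the constant $y$ for
$\epsilon=0$.

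Fix a small $\epsilon\ne0$. The maps $u_\epsilon(y_1(t),t)$ and
$u_0(y_2(t),t)$ glue to a map $c_y\colon\PP^1\to B$. It lifts to $\Bcal$ on
$|t|<2\rho$ and takes values in $B^\circ$ on $\rho<|t|<\infty$. On the annulus
it is close to $u_0(y,t)$. So it is not constant, and for fixed $t$ in the
annulus the points $c_y(t)$ fill an open set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{existence}]
Let $c$ be as in Lemma \ref{glue}. At a point of $\Sigma$ other than $\infty$
it meets some $D$ with multiplicity divisible by $e_D$. For each $E$ over $D$,
\eqref{local} shows that $c$ lifts locally to $X$ after a ramified cover of
degree $e_E/e_D$. By Lemma \ref{lifts} and the transfer, $e_E/e_D$ kills
$\alpha$ on the punctured disc. These integers have no common factor, so
$\alpha$ vanishes there. Composing $c$ with $t\mapsto t^k$ for a suitable $k$
we can split $Z$ near $\infty$. Then $\alpha$ vanishes near every point of
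$\Sigma$.

It follows that $\alpha$ comes from a class in
$H^1_c(C^\circ,\Lambda_\QQ/\Lambda)$. The obstruction
$\beta\in H^2_c(C^\circ,\Lambda)$ to lifting this class to $\Lambda_\QQ$ is
killed by some integer $k'\ge2$. Compose $c$ with a cyclic cover
$\PP^1\to\PP^1$ of degree $k'$ that is totally ramified over two points of
$C^\circ$. Over $C^\circ$ this cover is surjective on fundamental groups. Since
$H^2_c$ is the group of coinvariants, the trace map on $H^2_c$ is an
isomorphism. It sends the pull back of $\beta$ to $k'\beta=0$. So the
obstruction vanishes, and the new curve is admissible.

Thus the admissible curves cover an open subset of $B$. They lie in countably
many strata, so one of these strata is dominating.
\end{proof}

\section{Classes with finite monodromy}

We finally prove Proposition \ref{hodge}. When Green's infinitesimal criterion
\cite[Prop.~5.20]{V} holds, one can take for $T$ a Noether--Lefschetz locus. We
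do without that criterion by using the Ax--Schanuel theorem, which was applied
to the density of Hodge loci in \cite{E-S} and \cite{K-U}.

Choose a polarization $Q$ and trivialize $\VV$ over a ball $U\subset S$, with
fibre $V$. For a Hodge structure of weight zero we denote the part of type
$(i,-i)$ by an upper index $i$. Let $\hh\subset\End V_\QQ$ be the Lie algebra
of the algebraic monodromy group. It is semi-simple, and it and its ideals are
sub-Hodge structures at every point, see \cite{D}, \cite{A}. The period map
sends $U$ into an orbit $\check D$ of the connected complex monodromy group.
Its differential is a map $\theta\colon T_sS\to\hh_s^{-1}$. We use two
theorems.

\smallskip
(CDK) The connected components of the space of pairs $(s,\gamma)$, where
$\gamma$ is an integral Hodge class at $s$ in a polarizable variation on $S$,
are algebraic and finite over $S$, see \cite{CDK}.

(AS) Let $K\subset U$ be an irreducible analytic germ which the period map
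sends into an irreducible algebraic subvariety $\Xi\subset\check D$ with
${\rm codim}_{\check D}\,\Xi>{\rm codim}_S\,K$. Then $K$ lies in a proper weak
Mumford--Tate subvariety of $S$, see \cite[Thm.~1.1]{B-T}. In particular, the
monodromy algebra of the smooth part of the Zariski closure of $K$ is strictly
smaller than $\hh$.
\smallskip

For a real vector $\mu\in V_s^0$ consider the kernel
$$
K(s,\mu)=\{u\in T_sS:\theta_u\mu=0\},
$$
and let $k$ be the least dimension of such a kernel. By analyticity it is
attained on a dense open set of pairs $(s,\mu)$. Since
$\theta_u\mu\in V_s^{-1}$, we have $k\ge\dim S-p$. Call $\lambda\in V_\QQ$
\emph{good} if some parallel transport of it extends to a global flat section
over an irreducible variety of dimension $\ge k$ that is quasi-finite over $S$.
Rational multiples of good vectors are good, and a non-empty open cone meets
every coset of a lattice of full rank. So Proposition \ref{hodge} is a
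consequence of the following statement.

\begin{proposition}
There is a non-empty open subset of $V_\RR$ all of whose rational points are
good.
\end{proposition}

\begin{proof}
We use induction on $\dim S$, the case of a point being trivial. We are free to
replace $S$ by a finite \'etale cover. Put $r=\dim S-k$. Let $\Ncal$ be the
manifold of pairs $(s,\mu)$ with $s\in U$ and $\dim K(s,\mu)=k$. For such a
pair put
$$
\Phi=\{\phi\in V_s^1: Q(\phi,\theta_u\mu)=0\text{ for all }u\in T_sS\}.
$$

Consider the map $\tau\colon\Ncal\to V_\RR$ given by $(s,\mu)\mapsto\mu$. The
image of its differential consists of the real vectors whose component in
$V_s^{-1}$ lies in $\theta(T_sS)\mu$. This is the orthogonal complement of
$(\Phi\oplus\bar\Phi)_\RR$, a space on which $Q$ is definite. In particular
$\tau$ has constant rank. After shrinking $\Ncal$, its image is a submanifold
$M$, and its fibres $K_\mu\subset U$ are connected complex manifolds with
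tangent spaces $K(s,\mu)$. We may also assume that the stabilizer $\hh_\mu$ of
$\mu$ in $\hh_\CC$ has constant dimension.

The space $\Phi\oplus\bar\Phi$ is the orthogonal complement of $T_\mu M$, so it
is constant along $K_\mu$. Its intersections with $F^1$ and with $F^0$ are both
equal to $\Phi$. By Griffiths transversality $\Phi$ itself is constant along
$K_\mu$. The period map therefore sends $K_\mu$ into the subscheme
$$
\Xi=\{F\in\check D:\mu\in F^0,\ \Phi\subset F^1\}.
$$
The tangent space of $\check D$ at the image of $s$ is
$\hh^{-1}\oplus\hh^{-2}$. The Zariski tangent space of $\Xi$ is the kernel of
\begin{equation}\label{rank}
\hh^{-1}\oplus\hh^{-2}\to V^{-1}\oplus\Hom(\Phi,V^0\oplus V^{-1}),
\qquad \xi\mapsto(\xi\mu,\xi|_\Phi).
\end{equation}
Already the first component has rank at least $r$, as its image contains
$\theta(T_sS)\mu$. There are two cases.

\smallskip
\emph{First case: the map \eqref{rank} has rank $r$ everywhere on $\Ncal$.}
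Then $\hh^{-1}\mu=\theta(T_sS)\mu$, and an element of
$\hh^{-1}\oplus\hh^{-2}$ that kills $\mu$ also kills $\Phi$. The algebra
$\hh_\mu$ is graded, and its elements of positive degree kill $\Phi$ for
reasons of type. Using complex conjugation we find that
\begin{equation}\label{kill}
\hh_\mu^i\,\Phi=\hh_\mu^i\,\bar\Phi=0\qquad\text{for }i\ne0 .
\end{equation}
As $\hh_\CC\mu$ is a real sub-Hodge structure, we have
$V_\CC=\hh_\CC\mu\oplus(\hh_\CC\mu)^\perp$. Both summands are stable under
$\hh_\mu$, and the second contains $\Phi$ and $\bar\Phi$.

The vectors
$$
\lambda=\mu+\phi+\bar\phi,\qquad \mu\in M,\quad \phi\in\Phi\text{ small},
$$
fill an open subset of $V_\RR$. We show that such a $\lambda$ is good if it is
rational. Let $\xi\in\hh_\CC$ kill $\lambda$. Write $\xi=\xi'+\xi''$, with
$\xi'\in\hh_\mu$ and $\xi''$ in a fixed complement of $\hh_\mu$. If $\pi$ is
the projection to $\hh_\CC\mu$, then
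$$
\xi''\mu+\pi\,\xi''(\phi+\bar\phi)=0 .
$$
The map $\xi''\mapsto\xi''\mu$ is injective, so $\xi''=0$ when $\phi$ is small,
locally uniformly in $\mu$. Thus $\xi\in\hh_\mu$. By \eqref{kill} the vectors
$\xi\phi$ and $\xi\bar\phi$ lie in $V^1$ and $V^{-1}$, and so both vanish. We
have shown that
$$
\hh_\lambda=\hh_\mu\cap\hh_\phi\cap\hh_{\bar\phi}.
$$
The left hand side is defined over $\QQ$. The right hand side is graded at
every point of $K_\mu$, because $\mu$, $\phi$ and $\bar\phi$ keep their types
along $K_\mu$. For the same reason it contains $\theta_u$ for all $u$ tangent
to $K_\mu$.

Let $V'\subset V_\QQ$ be the subspace killed by $\hh_\lambda$. It contains
$\lambda$ and is a sub-Hodge structure at every point of $K_\mu$. This Hodge
structure is constant, since the $\theta_u$ kill it. Hence the inclusion of the
constant Hodge structure $V'$ is a Hodge class in $\Hom(V',\VV_\QQ)$ along
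$K_\mu$. By (CDK) it extends to a global flat section over a variety finite
over $S$ of dimension at least $\dim K_\mu=k$. So $\lambda$ is good.

\smallskip
\emph{Second case: the map \eqref{rank} has rank greater than $r$ somewhere.}
After shrinking $\Ncal$ this holds everywhere. Then $\Xi$ has codimension
greater than $r$ at the image of $s$, while $K_\mu$ has codimension $r$. By
(AS) the Zariski closure of $K_\mu$ has a monodromy algebra
$\nn\subsetneq\hh$. At the general points $s$ of $K_\mu$, and so by continuity
at all of them,
\begin{equation}\label{sub}
\nn\text{ is a sub-Hodge structure at }s,\qquad
\theta(K(s,\mu))\subset\nn_\CC .
\end{equation}
For fixed $\nn$ these are closed conditions on $\Ncal$, and $\hh$ has only
countably many rational subalgebras. By Baire's theorem we may shrink $\Ncal$
so that \eqref{sub} holds throughout with one and the same $\nn$.

Now $\nn$ is a sub-Hodge structure on an open subset of $U$, and hence on the
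whole universal cover of $S$. The monodromy translates of an integral generator
of $\bigwedge^{\dim\nn}\nn$ are therefore integral Hodge classes of a fixed
norm. They are finite in number, so $\nn$ is an ideal of $\hh$.

Let $\qq\ne0$ be the complementary ideal. After a finite \'etale cover it is a
variation of Hodge structure on $S$. Its monodromy is infinite, so its period
map is not constant. The kernel of the differential of this period map is
$\theta^{-1}(\nn_\CC)$, because $\nn$ is the centralizer of $\qq$.

Choose $(s,\mu)\in\Ncal$ such that this differential has maximal rank at $s$.
Near $s$ the fibre of the period map of $\qq$ is a manifold of dimension less
than $\dim S$, with tangent spaces $\theta^{-1}(\nn_\CC)$. It is the locus
where the identity is a Hodge class in $\Hom(\qq_s,\qq)$. So by (CDK) it is an
open piece of a smooth irreducible variety $S'$ that is quasi-finite over $S$.
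By \eqref{sub}, the kernels $K(s',\mu')$ at the nearby pairs with $s'\in S'$
are tangent to $S'$. Hence the number $k$ is the same for $S'$ as for $S$. A
vector that is good for $S'$ is then good for $S$, and the induction hypothesis
applies.
\end{proof}

\end{document}
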